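\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{opr}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\renewcommand\phi{\varphi}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rd}{rd}

\begin{document}
\title{On the minimal volume of sets of conjugate algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The product of all differences of $n$ conjugate algebraic integers is, up
to sign, the discriminant of their minimal polynomial. How small can it be?
Roots of unity give discriminants of size $n^{n-o(n)}$. We halve the
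exponent: for every $n$ there is a monic integer polynomial of degree $n$
with Galois group $S_n$ and discriminant at most $n^{n/2+o(n)}$ in absolute
value. If irreducibility is dropped, then for infinitely many $n$ we reach
$(Cn)^{n/3}$ over $\Z$ and $(Cn)^{n/4}$ over the Gaussian integers.
\end{abstract}

\section{Introduction}

Let $X=\{\alpha_1,\dots,\alpha_n\}$ be a set of algebraic integers. Its
\emph{volume} $V(X)=\prod_{j<k}(\alpha_j-\alpha_k)$ is the determinant of
the interpolation problem with nodes $X$. Volkov and Petrov \cite{VP} showed
that a set of $n$ nodes in $\Z[i]$ which tests polynomials of degree less
than $n$ for being integer-valued must have the least possible volume, and
deduced that such sets do not exist for large $n$. The same is now known in
every number field other than $\Q$ \cite{BFS,FS}.

Inside a fixed field the volume is forced to be huge, because many nodes
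share a residue modulo each small prime. Here we study the minimal volume
when the field is not fixed and only the set $X$ as a whole is rational.
Then $X$ is the set of roots of a monic polynomial $f\in\Z[t]$, and
$V(X)^2=\disc f$. The natural measure of size is the \emph{root discriminant}
$$\rd f=|\disc f|^{1/n},\qquad n=\deg f.$$

How small $\rd f$ can be is a classical problem (see the surveys
\cite{Odl,Rob}). The known lower bounds are constants, coming from the
bounds of Minkowski and Odlyzko for fields. As for examples, $t^n-t-1$ has
Galois group $S_n$ and root discriminant about $n$. Suitable cyclotomic
polynomials have root discriminant of order $n\log\log n/\log n$, a bound
which goes back to Scholz \cite{Sch}. Simon \cite{Sim} reached $O(\sqrt n)$
with reducible polynomials, by multiplying many cyclotomic ones. To our
knowledge these are the best bounds in the literature; in particular,
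irreducible polynomials with $\rd f\leq n^{1-c}$ for a fixed $c>0$ and
arbitrarily large $n$ were not known. The corresponding problem for fields is
different: class field towers have bounded root discriminant, but they are
not known to provide generators of small index.

We prove two theorems.

\begin{teor}\label{1}
For every $n$ there is a monic irreducible polynomial $f_n\in\Z[t]$ of degree
$n$ with Galois group $S_n$ such that
$$\rd f_n\leq n^{1/2+o(1)}\qquad(n\to\infty).$$
\end{teor}

\begin{teor}\label{2}
There is an absolute constant $C$ such that, for infinitely many $n$ in each
case, there is a monic polynomial $f$ of degree $n$ without multiple roots
for which

1) $f\in\Z[t]$ is irreducible and $\rd f\leq Cn^{1/2}$;

2) $f\in\Z[t]$ and $\rd f\leq Cn^{1/3}$;

3) $f\in\Z[i][t]$ and $\rd f\leq Cn^{1/4}$.
\end{teor}

Theorem \ref{1} contains, in particular, Scholz's conjecture that the least
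root discriminant of a field of degree $n$ is $o(n)$ (see \cite{Lem}). Both
theorems are upper bounds. We do not decide whether $\rd f$ must tend to
infinity with $n$.

The idea is the following. When the roots of $f$ follow very closely a measure
of logarithmic energy zero, $\rd f$ is governed by the reciprocal of the
distance between neighbouring roots. This distance is $1/n$ on a circle, but
$1/\sqrt n$ if the roots fill a region of the plane. We obtain such roots as
the parameters $t$ for which $(0,0)$ is a torsion point of the curve
$y^2+ty=x^3+x$. The family is chosen so that no prime contributes to the energy.

The potential and the measure attached to a section of an elliptic surface,
and the vanishing of their global energy, are due in general to DeMarco and
Mavraki \cite{DM}, building on work of Tate and Silverman. We prove directly
what is needed for our surface. Lemma \ref{energy} is a version of Mahler's
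inequality \cite{Mah}, proved by the smoothing method of \cite{FRL}. Parts 2
and 3 of Theorem \ref{2} use Simon's way of multiplying polynomials. Over
imaginary quadratic fields, integral generators built from torsion points of
curves with complex multiplication are classical \cite{CT}, and part 3 belongs
to that circle of ideas. Passing from such polynomials to $\Z[t]$ by taking
norms brings in the resultants of the conjugate factors, and for this reason
we work over $\Z$ with a different construction.

Below, $C$ denotes absolute positive constants, not always the same, and
$\log^+x=\max(\log x,0)$.

\section{Proof of Theorem \ref{1}}

Consider the cubic over $\Z[t]$ and its point
$$E:\ y^2+ty=x^3+x,\qquad P=(0,0).$$
Its discriminant is $\Delta=-27t^4-64$ and its $j$-invariant is
$-48^3/\Delta$. The point $P$ is nonsingular on every fibre, in every
characteristic. So it is a section of the smooth part of $E$, which is a
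commutative group scheme over $\Z[t]$ with zero $O$.

We recall the properties of division polynomials (see \cite[Exercise 3.7]{S1}).

\begin{prop}\label{div}
The division polynomial $\Psi_m$ of a Weierstrass cubic lies in the ring
$\Z[a_1,\dots,a_6,x,y]$. It is homogeneous of weight $m^2-1$, where $a_j,x,y$
have weights $j,2,3$. We have $\Psi_1=1$, $\Psi_2=2y+a_1x+a_3$ and
\begin{gather*}
x(mQ)=x(Q)-\frac{\Psi_{m+1}\Psi_{m-1}}{\Psi_m^2}(Q),\qquad
\Psi_{km}(Q)=\Psi_k(mQ)\Psi_m(Q)^{k^2},\\
\Psi_{2m+1}=\Psi_{m+2}\Psi_m^3-\Psi_{m-1}\Psi_{m+1}^3,\\
\Psi_2\Psi_{2m}=\Psi_m(\Psi_{m+2}\Psi_{m-1}^2-\Psi_{m-2}\Psi_{m+1}^2),\\
\Psi_{m+2}\Psi_{m-2}=\Psi_2^2\Psi_{m+1}\Psi_{m-1}-\Psi_3\Psi_m^2 .
\end{gather*}
Moreover, $\Psi_6/(\Psi_2\Psi_3)=\Psi_5-(\Psi_4/\Psi_2)^2$ is a monic
polynomial of degree $12$ in $x$ over $\Z[a_1,\dots,a_6]$.
\end{prop}

Put $\psi_m=\Psi_m(P)\in\Z[t]$. Then $\psi_1=1$, $\psi_2=t$, $\psi_3=-1$,
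$\psi_4=-t(t^4+2)$ and
\begin{equation}\label{somos}
\psi_{m+2}\psi_{m-2}=t^2\psi_{m+1}\psi_{m-1}+\psi_m^2 .
\end{equation}

\begin{lem}\label{psi}
1) We have $\deg\psi_m\leq(m^2-1)/3$. If $3\nmid m$, then equality holds and
the leading coefficient is $\pm1$.

2) For any ring homomorphism $\Z[t]\to R$, we have $mP=O$ over $R$ if and only
if $\psi_m$ maps to zero. Consequently
$(\psi_m,\psi_k)=(\psi_{\gcd(m,k)})$ as ideals of $\Z[t]$.
\end{lem}

\begin{proof}
1) The degree bound holds because $t=a_3$ has weight $3$. By homogeneity, the
coefficient of $t^{(m^2-1)/3}$ is the value of $\Psi_m$ at the point $(0,0)$ of
the curve $y^2+y=x^3$. This point has order $3$, so the value is zero when
$3\mid m$. For $m=1,2,4$ the values are $1,1,-1$. In the formula for
$\Psi_{2m+1}$ or $\Psi_{2m}$ with index prime to $3$, exactly one of the two
terms survives. By induction all the remaining values are $\pm1$.

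2) First, $(\psi_m,\psi_{m+1})=(1)$. Otherwise fix a maximal ideal containing
two consecutive terms $\psi_m,\psi_{m+1}$, and take $m$ minimal. Then
$m\geq4$, and (\ref{somos}) with $m-1$ in place of $m$ shows that the ideal
contains $\psi_{m-1}$, a contradiction. Together with part 1 this also shows
that no $\psi_m$ is zero.

For $m\geq2$ write $mP=(\phi_m/\psi_m^2,\ \omega_m/\psi_m^3)$, where
$\phi_m=-\psi_{m+1}\psi_{m-1}$. The equation of $E$ gives
\begin{equation}\label{omega}
\omega_m^2+t\omega_m\psi_m^3=\phi_m^3+\phi_m\psi_m^4 .
\end{equation}
Hence $\omega_m\in\Z[t]$, and both $\phi_m$ and $\omega_m$ are invertible modulo
$\psi_m$. So the section $mP$ is given over all of $\Z[t]$ by the projective
coordinates $(\phi_m\psi_m:\omega_m:\psi_m^3)$. It meets $O=(0:1:0)$ along the
ideal $(\phi_m\psi_m,\psi_m^3)=(\psi_m)$. The last assertion follows from the
group law over $\Z[t]/(\psi_m,\psi_k)$ and over $\Z[t]/(\psi_{\gcd(m,k)})$.
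\end{proof}

The next polynomials will serve as substitutes for powers of $t$.

\begin{lem}\label{blocks}
1) Let $m=2^k$, $k\geq0$. With a suitable sign, $A_m=\pm\psi_{2m}/\psi_m$ is a
monic integer polynomial of degree $m^2$, and $A_m\equiv t^{m^2}\pmod 2$. If
$k\geq1$, then $A_m(0)=\pm2$, so $A_m$ is irreducible.

2) Let $m=3^k$, $k\geq1$. Then $B_m=\psi_{6m}\psi_m/(\psi_{2m}\psi_{3m})$ is a
monic integer polynomial of degree $8m^2$, and $B_m\equiv t^{8m^2}\pmod 3$.
\end{lem}

\begin{proof}
1) The first assertion follows from Lemma \ref{psi}. If
$t_0\in\overline{\F}_2$ is nonzero, then the fibre over $t_0$ is smooth with
$j=0$. It is therefore supersingular and has no points of order $2$, so
$\psi_{2m}(t_0)\ne0$. Thus $0$ is the only root of $A_m$ modulo $2$. For
$k\geq1$ we have $\pm A_m=\psi_m^3\Psi_2(mP)=2\omega_m+t\psi_m^3$. Here
$\psi_m(0)=0$, and $\omega_m(0)=\pm1$ because $\omega_m$ is invertible modulo
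$\psi_m$. Eisenstein's criterion applies.

2) By Proposition \ref{div},
$$B_m=\psi_m^{24}\,\frac{\Psi_6}{\Psi_2\Psi_3}(mP)
=\phi_m^{12}+\sum_{j=1}^{12}c_j(t)\,\phi_m^{12-j}\psi_m^{2j},$$
where $c_j\in\Z[t]$ and $\deg c_j\leq2j/3$. The polynomial $\phi_m$ has degree
$2m^2/3$ and leading coefficient $\pm1$, while $\deg\psi_m<(m^2-1)/3$. So the
first term is monic of degree $8m^2$ and the others have lower degree. All
fibres in characteristic $3$ are smooth with $j=0$, hence supersingular. If
$t_0\in\overline{\F}_3$ is a root of $B_m$, then $6mP=O$ on the fibre over
$t_0$. Hence $2P=O$, that is, $t_0=0$.
\end{proof}

Now we estimate these polynomials on $\C$. We use the N\'eron function
$\lambda$ of a complex elliptic curve. It is defined away from $O$ and does
not depend on the Weierstrass equation.

\begin{prop}\label{neron}
1) On $\C^*/q^{\Z}$, with $a=\log|u|$ and $b=-\log|q|>0$,
$$\lambda(u)=\frac{a^2}{2b}+\frac a2+\frac b{12}
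-\log\Bigl|(1-u)\prod_{k\geq1}(1-q^ku)(1-q^k/u)\Bigr| .$$

2) For a Weierstrass equation with discriminant $\Delta$,
$$\log|\Psi_m(Q)|=m^2\lambda(Q)-\lambda(mQ)+\frac{m^2-1}{12}\log|\Delta| .$$

3) The function $\lambda$ is even, square integrable, and has mean zero for the
Haar measure. Also $\lambda(mQ)=\sum_{mT=O}\lambda(Q+T)$ and
$\lambda\geq-C-\frac1{24}\log^+|j|$.
\end{prop}

For parts 1 and 2 see \cite[Chapter VI, \S3 and Exercise 6.4]{S2}. Part 3
follows from part 1. For the lower bound one takes $q=e^{2\pi i\tau}$ with
$\tau$ in the standard fundamental domain, and $|q|^{1/2}\leq|u|\leq1$.

Let $S\subset\C$ be the set of the four roots of $\Delta$. None of them is an
algebraic integer. Put
$$\delta(t)=\min(1,\operatorname{dist}(t,S)),\qquad
W(t)=\log(2+|t|)+\log^+\frac1{|\Delta(t)|}.$$
For $t\notin S$ let $\lambda_t$ be the N\'eron function of the fibre $E_t$.
Then $\lambda_t\geq-CW(t)$.

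\begin{opr}
The \emph{potential} of the family is
$U(t)=3\lambda_t(P)+\frac14\log|\Delta(t)|$.
\end{opr}

Part 2 of Proposition \ref{neron} becomes
\begin{equation}\label{main}
\log|\psi_m(t)|=\frac{m^2-1}3\,U(t)+\lambda_t(P)-\lambda_t(mP).
\end{equation}
Locally on $\C\setminus S$ we may write $E_t=\C/(\Z+\Z\tau(t))$ with
holomorphic $\tau$, and $P=\beta_1(t)+\beta_2(t)\tau(t)$ with real
$\beta_1,\beta_2$. The map $\beta=(\beta_1,\beta_2)$ is known as the Betti map.

\begin{lem}\label{pot}
The function $U$ extends continuously to $\C$, and $U(t)=\log|t|+o(1)$ at
infinity. There is a probability measure $\mu$ with density $\rho$ such that
$$U(t)=\int\log|t-w|\,d\mu(w),\qquad \rho\leq C\delta^{-2},\qquad
\int W\,d\mu<\infty .$$
Outside $S$, the density $\rho$ is three times the Jacobian of $\beta$.
\end{lem}

\begin{proof}
On a small disc around any $t_0\in\C$ there are holomorphic functions $q$ and
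$u$ such that $(E_t,P)\cong(\C^*/q(t)^{\Z},u(t))$ for $t\notin S$, and neither
$u$ nor $\Delta/q$ has zeros or poles. For $t_0\in S$ this is the Tate
uniformization: $\Delta$ has a simple zero at $t_0$, the fibre is nodal, and $P$
passes through its smooth part. Since $P\neq O$ on every fibre, the product in
part 1 of Proposition \ref{neron} has no zeros on the disc. Therefore
$$U=\frac{3a^2}{2b}+(\text{a function harmonic on the whole disc}),$$
where $a=\log|u|$ and $b=-\log|q|$. In particular $U$ is continuous at $t_0$.
Outside $S$ the functions $a$ and $b$ are harmonic, so
$$\rho:=\frac{\nabla^2U}{2\pi}=\frac3{2\pi b}\Bigl|\nabla a-\frac ab\nabla b\Bigr|^2 .$$
This is nonnegative, and it is $O(\delta^{-2})$ near $S$. Isolated singularities
of bounded subharmonic functions are removable and carry no mass. So $U$ is
subharmonic on $\C$, and its Riesz measure $\mu$ has density $\rho$.

Write $u=e^{2\pi iz}$ and $q=e^{2\pi i\tau}$, so that $z=\beta_1+\beta_2\tau$.
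Then $\beta_2=-a/b$ and $\rho=3|z'-\beta_2\tau'|^2/\operatorname{Im}\tau$. This
is three times the Jacobian of $\beta$, because
$d\beta_1+\tau\,d\beta_2=(z'-\beta_2\tau')\,dt$.

Near infinity put $t=v^{-3}$, $x=v^{-2}X$, $y=v^{-3}Y$. The curve becomes
$Y^2+Y=X^3+v^4X$, with discriminant $\widetilde\Delta=v^{12}\Delta$, and it is
smooth at $v=0$. So $U(t)=\log|t|+\widetilde U(v)$, where
$\widetilde U=3\lambda(P)+\frac14\log|\widetilde\Delta|$ is smooth near $v=0$.
At $v=0$ we have $2P=-P$ and $\Psi_2(P)=1$, so part 2 of Proposition
\ref{neron} gives $\widetilde U(0)=0$. Hence $U(t)=\log|t|+o(1)$ and
$\rho(t)=O(|t|^{-8/3})$.

It follows that $\mu$ is finite and that its logarithmic potential is
$\mu(\C)\log|t|+o(1)$ at infinity. This potential differs from $U$ by a harmonic
function of logarithmic growth, that is, by a constant. Thus $\mu(\C)=1$ and
the constant is zero. Finally, $W$ is integrable because $\rho$ decays and $U$
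is finite on $S$.
\end{proof}

\begin{opr}
The \emph{height} of a monic polynomial $f$ is
$$h(f)=\sum_{f(\alpha)=0}U(\alpha)=\int\log|f|\,d\mu ,$$
where roots are counted with multiplicity.
\end{opr}

The bound $\lambda_t\geq-CW$, formula (\ref{main}) and the relation in part 3 of
Proposition \ref{neron} give, outside finite sets of $t$,
\begin{align}
\log|A_m|-m^2U&=-\sum_{T\text{ of order }2}\lambda_t(mP+T)\leq CW,\label{A}\\
\log|B_m|-8m^2U&=-\sum_{T\text{ of order }6}\lambda_t(mP+T)\leq CW,\label{B}\\
\log|\psi_m|-\tfrac{m^2-1}3\,U&\leq CW.\label{Z}
\end{align}
In (\ref{Z}) we also used $\lambda_t(P)=U/3-\frac1{12}\log|\Delta|\leq CW$.

\begin{lem}\label{energy}
1) If a monic $f\in\Z[t]$ divides some $\psi_m$, then $h(f)=0$.

2) We have $\int U\,d\mu=0$.

3) If $f\in\Z[t]$ is monic of degree $n$ and has no multiple roots, then
$$\log|\disc f|\leq\frac n2\log n+(2n+4)\,h(f)+Cn .$$
\end{lem}

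\begin{proof}
Let $f$ divide $\psi_m$ and let $\alpha$ be a root of $f$. Then $\alpha\notin S$
and $(m+1)P=P$ on $E_\alpha$. By (\ref{main}),
$$\log|\psi_{m+1}(\alpha)|=\frac{m^2+2m}3\,U(\alpha).$$
Since $(\psi_m,\psi_{m+1})=(1)$, the product of the numbers
$\psi_{m+1}(\alpha)$ over the roots of $f$ is $\pm1$. This proves part 1.

Put $I=\int U\,d\mu$. Let $f$ be as in part 3, with roots
$\alpha_1,\dots,\alpha_n$. Let $\sigma_j$ be the uniform probability measure on
the circle with centre $\alpha_j$ and radius $r_j=\delta(\alpha_j)/(2\sqrt n)$,
and let $\nu=\sum\sigma_j$. Inside the $j$-th circle
$\rho\leq C\delta(\alpha_j)^{-2}$, so Jensen's formula gives
$$\int U\,d\sigma_j\leq U(\alpha_j)+C/n .$$
The integral $\iint\log|z-w|\,d\sigma_j(z)\,d\sigma_k(w)$ equals $\log r_j$ for
$j=k$. For $j\neq k$ it is at least $\log|\alpha_j-\alpha_k|$, by
subharmonicity. The signed measure $\nu-n\mu$ has total mass zero, and so the
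double integral of $\log|z-w|$ against it is nonpositive. (This is
\cite[Lemma I.1.8]{ST}. To meet the assumption of compact support, restrict
$\mu$ to a large disc, normalize, and pass to the limit.) Hence
$$\log|\disc f|+\sum\log r_j\leq2n\int U\,d\nu-n^2I\leq2n\,h(f)-n^2I+Cn .$$

It remains to bound the radii from below. We have
$|\Delta(t)|\leq C\delta(t)(1+|t|)^4$ and $\log(1+|t|)\leq U(t)+C$. Also
$\prod\Delta(\alpha_j)$ is a nonzero integer. Therefore
$-\sum\log\delta(\alpha_j)\leq4h(f)+Cn$, and
\begin{equation}\label{withI}
\log|\disc f|\leq\frac n2\log n+(2n+4)\,h(f)-n^2I+Cn .
\end{equation}
Apply this to $f=A_m$ and let $m=2^k\to\infty$. The left side is nonnegative and
$h(A_m)=0$, so $I\leq0$. On the other hand, integrating (\ref{A}) gives
$0=h(A_m)\leq m^2I+C$, so $I\geq0$. Thus $I=0$, and (\ref{withI}) is part 3.
\end{proof}

So it is enough to find in every degree $n$ a monic polynomial with Galois
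group $S_n$ and height at most $o(\log n)$. We shall multiply about $\log n$ of
the polynomials $A_m$ or $B_m$, and we need cancellation between their
fluctuations.

\begin{lem}\label{cancel}
Let $\xi_k$ be the left side of (\ref{A}) with $m=2^k$, or let $\xi_k$ be the
left side of (\ref{B}) with $m=3^k$. Then, uniformly in $c_k\in[0,8]$,
$$\int\max\Bigl(0,\sum_{k=1}^Kc_k\xi_k\Bigr)\,d\mu=o(K)\qquad(K\to\infty).$$
\end{lem}

\begin{proof}
Let $\ell=2$ or $\ell=3$ respectively. Identify the fibres locally with the torus
$\mathbb{T}=\R^2/\Z^2$ by means of the basis $1,\tau(t)$. Then
$\xi_k(t)=g_t(\ell^k\beta(t))$, where $-g_t$ is the sum of the translates of
$\lambda_t$ by a fixed finite set of torsion points. So $g_t\in L^2(\mathbb{T})$
has mean zero. By part 1 of Proposition \ref{neron}, on the square
$|\gamma_1|,|\gamma_2|\leq1/2$ the function
$\lambda_t(\gamma)+\log|\gamma_1+\gamma_2\tau(t)|$ is jointly continuous in $t$
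and $\gamma$. Hence $g_t-g_{t_0}\to0$ uniformly as $t\to t_0$, on the complement
of the finite set of poles.

Fix $\eps>0$. The open set $\{t\notin S:\rho(t)>0\}$ has full measure $\mu$. Each
of its points $t_0$ has a neighbourhood which $\beta$ maps diffeomorphically
into $\mathbb{T}$ and on which $|g_t-g_{t_0}|\leq\eps$. Choose finitely many
disjoint Borel sets $D_j$, each inside such a neighbourhood of a point $t_j$,
so that the integral of $W\,d\mu$ over the complement of their union is less
than $\eps$. By (\ref{A}) or (\ref{B}), this complement contributes at most
$C\eps K$. Replacing $g_t$ by $g_{t_j}$ on every $D_j$ costs at most $8\eps K$
in total. By the last assertion of Lemma \ref{pot}, what remains on $D_j$ is at most
$$3\,\Bigl\|\sum_{k=1}^Kc_k\,g_{t_j}(\ell^k\gamma)\Bigr\|_{L^2(\mathbb{T})}.$$
This is $o(K)$. Indeed, multiplication by $\ell^k$ preserves the Haar measure, so
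we may approximate $g_{t_j}$ in $L^2$ by a trigonometric polynomial $g$ without
constant term. The functions $g(\ell^k\gamma)$ and $g(\ell^{k'}\gamma)$ are
orthogonal once $|k-k'|$ is large, and so the corresponding sum for $g$ has norm
$O_g(\sqrt K)$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

For a polynomial $F$ and an integer $j\geq0$ put
$$\eta_j(F)=\int\max(0,\log|F|-jU)\,d\mu .$$
Then
\begin{equation}\label{eta}
\begin{gathered}
\eta_{j+k}(FG)\leq\eta_j(F)+\eta_k(G),\\
\eta_j(F+G)\leq\eta_j(F)+\eta_j(G)+\log2 .
\end{gathered}
\end{equation}
Also $\eta_1(t)$ is finite, as is $\eta_0$ of a constant. By part 2 of Lemma
\ref{energy}, $h(f)\leq\eta_n(f)$ for every monic $f$ of degree $n$.

\begin{lem}\label{eis}
For $\ell\in\{2,3\}$ and $1\leq j\leq n$ there is a monic
$F_{\ell,j}\in\Z[t]$ of degree $j$ which satisfies Eisenstein's condition at
$\ell$, such that $\eta_j(F_{\ell,j})=o(\log n)$ uniformly in $j$.
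\end{lem}

\begin{proof}
For $\ell=2$ write $j-1=r+\sum_{k\geq1}c_k4^k$ with $0\leq r,c_k\leq3$, and put
$X=t^r\prod A_{2^k}^{c_k}$. For $\ell=3$ write $j-1=r+\sum_{k\geq1}8c_k9^k$ with
$0\leq r<72$ and $0\leq c_k\leq8$, and put $X=t^r\prod B_{3^k}^{c_k}$. In both
cases $X$ is monic of degree $j-1$ and $X\equiv t^{j-1}\pmod\ell$. By Lemma
\ref{cancel}, $\eta_{j-1}(X)=o(\log n)$.

By Gauss's theorem on three squares, there are odd positive integers
$m_1,m_2,m_3$ with
$$m_1^2+m_2^2+m_3^2=8\lfloor(j-1)/8\rfloor+3 .$$
Put $Z=(\psi_{m_1}\psi_{m_2}\psi_{m_3})^3$. By Lemma \ref{psi} we have
$\deg Z\leq j-1$. Also $Z(0)=\pm1$, because $(\psi_m,t)=(\psi_m,\psi_2)=(1)$ for
odd $m$. From (\ref{Z}) and $|U|\leq CW$ we get $\eta_j(Z)\leq C$. Now
$F_{\ell,j}=tX+\ell Z$ has all the required properties.
\end{proof}

We can now finish the proof. We may assume that $n$ is large, since for the
remaining $n$ any monic integer polynomial with group $S_n$ will do. Choose a
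prime $p$ with $n/2<p\leq n-20$, and put $r=n-p$. Split $n$ into distinct parts
$n_1,\dots,n_s$, all prime to $3$, as follows. For even $n$ take whichever of
$(p,1,r-1)$ and $(p,2,r-2)$ is suitable. For odd $n$ take whichever of
$(p,1,2,r-3)$ and $(p,1,4,r-5)$ is suitable. In both cases $n-s$ is odd. Put
$$G=F_{3,n_1}\cdots F_{3,n_s},\qquad f_n=729\,F_{2,n}-728\,G .$$
The polynomial $f_n$ is monic of degree $n$. It is congruent to $F_{2,n}$ modulo
$4$, so it is irreducible by Eisenstein's criterion.

The $3$-adic Newton polygon of $G$ has $s\leq4$ sides, of height $1$ and of
distinct lengths $n_1,\dots,n_s$. Since $f_n\equiv G\pmod{3^6}$, the polygon of
$f_n$ is the same. So over $\Q_3$ the polynomial $f_n$ is a product of Eisenstein
polynomials of degrees $n_1,\dots,n_s$. The ramification is tame, and a generator
of the inertia group permutes the roots with cycle lengths $n_1,\dots,n_s$. This
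permutation is odd, and one of its powers is a $p$-cycle, because the other
lengths are less than $p$. A transitive group containing a cycle of prime length
$p>n/2$ is primitive. By Jordan's theorem \cite[Theorem 3.3E]{DiM}, a primitive
group containing a cycle of prime length $p\leq n-3$ contains the alternating
group. Thus the Galois group of $f_n$ is $S_n$.

Finally, (\ref{eta}) and Lemma \ref{eis} give
$h(f_n)\leq\eta_n(f_n)=o(\log n)$. By part 3 of Lemma \ref{energy},
$\log|\disc f_n|\leq(\frac12+o(1))\,n\log n$. This completes the proof of
Theorem \ref{1}.

\section{Examples with smaller volume}

This section contains the proof of Theorem \ref{2}.

\medskip
1) Take $f=A_{2^k}$ with $k\geq1$. It is irreducible of degree $n=4^k$ and has
height zero. By Lemma \ref{energy}, $\rd f\leq C\sqrt n$. The first two of these
polynomials are
$$t^4+2,\qquad t^{16}+4t^{12}-10t^4-2 .$$

2) First we show that $\psi_m$ has no multiple roots when $3\nmid m$. Let
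$(r,-t_0)$ be a point of the curve $E_0:Y^2=X^3+X$ over $\overline{\F}_3$. The
substitution $X=x+r$, $Y=y-t_0$ identifies the fibre of $E$ over $t_0$ with
$E_0$ and sends $P$ to $(r,-t_0)$. So each of the $m^2-1$ nonzero $m$-torsion
points of $E_0$ gives a root $t_0$ of $\psi_m$ modulo $3$. Each root arises from
at most three points. Hence $\psi_m$ has $(m^2-1)/3=\deg\psi_m$ distinct roots
modulo $3$, and therefore also in $\C$.

For $3\nmid m$ let $\Phi_m\in\Z[t]$ be the monic polynomial whose simple roots
are the $\alpha\in\C$ for which $P$ has exact order $m$ on $E_\alpha$. Then
$\psi_m=\pm\prod_{d\mid m}\Phi_d$. For $m>1$, M\"obius inversion gives
$$\deg\Phi_m=\frac{m^2}3\prod_{p\mid m}(1-p^{-2}),$$
which lies between $m^2/6$ and $m^2/3$. By Lemma \ref{energy},
$\rd\Phi_m\leq Cm$.

Let $f$ be the product of the $\Phi_m$ over $M<m\leq2M$, $3\nmid m$. If $m\neq k$
are two such indices, then $d=\gcd(m,k)$ is smaller than both. So $\Phi_m$
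divides $\psi_m/\psi_d$ and $\Phi_k$ divides $\psi_k/\psi_d$. By Lemma \ref{psi}
these two quotients generate the unit ideal of $\Z[t]$. Hence the resultant of
$\Phi_m$ and $\Phi_k$ is $\pm1$, and $|\disc f|=\prod|\disc\Phi_m|$. Thus
$\rd f\leq CM$, while $n=\deg f\geq M^3/C$.

\medskip
3) Here we use the single curve $y^2=x^3-x$, on which $\Z[i]$ acts by
$i(x,y)=(-x,iy)$. Choose algebraic integers $r,a_1,a_3$ with $r^2=1+2i$,
$a_1^2=6r$, $a_3^2=ir$. The substitution $x=2X+r$, $y=\sqrt2\,(2Y+a_1X+a_3)$
gives the equation
$$Y^2+a_1XY+a_3Y=X^3+a_4X,\qquad a_4=(1+3i-a_1a_3)/2 .$$
Its discriminant is $1$, and $a_4$ is integral because $a_4^2-(1+3i)a_4+1=0$. So
this model has good reduction everywhere. The function
$$w=X(X+r)=\frac{x^2-1-2i}4$$
is defined over $\Q(i)$. Its fibres are the orbits of the group
$\{\pm1,\pm i\}$, and
\begin{equation}\label{w}
w(Q)-w(Q')=\bigl(X(Q)-X(Q')\bigr)\bigl(X(Q)-X(iQ')\bigr).
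\end{equation}

Let $v$ be a non-archimedean valuation of $\overline{\Q}$, lying over a Gaussian
prime $\varpi$. For a point $R\neq O$ put $e_v(R)=\max(0,-v(X(R))/2)$. This is
positive exactly when $R$ reduces to $O$, and it is then the valuation of the
parameter $T=-X/Y$ of $R$ in the formal group. We need three standard facts.

(i) If $e_v(Q)=e_v(Q')=0$ and $Q\neq\pm Q'$, then
$$v(X(Q)-X(Q'))=e_v(Q+Q')+e_v(Q-Q').$$
This is the quasi-parallelogram law for local heights \cite[Exercise 6.3]{S2}.

(ii) A torsion point $R$ with $e_v(R)>0$ is killed by a power of $\varpi$.
Indeed, $a\in\Z[i]$ acts on the formal group by a power series
$[a](T)=aT+\cdots$, which is invertible when $v(a)=0$.

(iii) For $a\neq0$, the sum of $e_v(R)$ over the nonzero points killed by $a$
equals $v(a)$. This follows from the Weierstrass preparation theorem applied to
$[a](T)/T$.

Let $M$ be large. Let $\mathcal{T}$ be the set of torsion points $Q$ whose
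annihilator $(a_Q)$ is not a power of a prime and satisfies $M<|a_Q|^2\leq2M$.
There are $|(\Z[i]/a)^*|$ points with annihilator $(a)$. The sum of these numbers
over all ideals of norm in $(M,2M]$ is asymptotic to a positive constant times
$M^2$, and prime powers contribute $O(M^2/\log M)$. So $|\mathcal{T}|\geq M^2/C$.
The set $\mathcal{T}$ is stable under the Galois group of $\overline{\Q}/\Q(i)$.
By (ii), all $w(Q)$ with $Q\in\mathcal{T}$ are algebraic integers. Thus the
$n=|\mathcal{T}|/4$ distinct numbers $w(Q)$ are the roots of a monic polynomial
$f\in\Z[i][t]$.

Fix $Q\in\mathcal{T}$. By (\ref{w}) and (i),
$$v\bigl(f'(w(Q))\bigr)=\sum_{Q'\in\mathcal{T}\setminus\{\pm Q,\pm iQ\}}e_v(Q-Q').$$
If a term is nonzero, then by (ii) the annihilators of $Q$ and $Q'$ differ by a
power of $\varpi$. Both have norm in $(M,2M]$ and $|\varpi|^2\geq2$, so they
coincide. Hence $a_Q$ kills $Q-Q'$, and by (iii) the sum is at most $v(a_Q)$.
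This holds for all $v$, so $f'(w(Q))$ divides $a_Q$. Therefore $\disc f$ divides
in $\Z[i]$ a product of $n$ numbers of absolute value at most $\sqrt{2M}$. So
$\rd f\leq\sqrt{2M}\leq Cn^{1/4}$, and the proof of Theorem \ref{2} is complete.

\medskip
In parts 2 and 3 the gain over the exponent $1/2$ comes from putting together
torsion points of different orders. Such points are never conjugate, and we see
no analogue of this gain for a single Galois orbit. This suggests that Theorem
\ref{1} is sharp.

\begin{conj}
The least root discriminant of a monic irreducible polynomial of degree $n$ in
$\Z[t]$ is $n^{1/2+o(1)}$.
\end{conj}

Theorem \ref{1} is the upper half of this statement. Parts 2 and 3 of Theorem
\ref{2} show that a proof of the lower half would have to use irreducibility.

\end{document}
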